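\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\pbp}{\partial\bar{\partial}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of algebraic criteria]
{Failure of algebraic criteria for the Monge-Amp\`ere equation for $(p,p)$-forms and the deformed Hermitian-Yang-Mills equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Monge-Amp\`ere equation for $(p,p)$-forms on a compact K\"ahler manifold is solvable as soon as it has one admissible function. For $p=1$, the existence of such a function is decided by intersection numbers. We show that no criterion of this kind exists for any $1<p<n$: solvability, and the maximal time of the associated flow, depend on the background K\"ahler metric and not only on its class. We prove the same for the deformed Hermitian-Yang-Mills equation, at every subcritical phase if $n\geq 4$, and at subcritical phases near the critical one if $n=3$. Hence its solvability is not equivalent to any stability condition on the classes. When the background metric is allowed to vary, admissibility becomes $q$-positivity, and we show that this property is not preserved by automorphisms of $\bC$. As a consequence, the converse of the Andreotti-Grauert theorem fails for every $0<q<n-1$, including $q=1$ and the case of threefolds.

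{\em Mathematical Subject Classification (MSC2020):}
35J60, 32W20, 32F10, 32Q15, 53C07.
\end{abstract}

\maketitle

\section{Introduction}

A guiding principle in K\"ahler geometry is that the solvability of a natural fully nonlinear PDE should be decided by algebraic geometry. The model is the complex Monge-Amp\`ere equation. By Yau \cite{Yau78} it is solvable in every K\"ahler class, and by Demailly-P\u{a}un \cite{DP04} the K\"ahler classes are determined by their intersection numbers with subvarieties. In this paper we show that the principle fails for two other equations.

Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $1\leq p<n$. A $(p,p)$-form $\Omega$ is called positive if its coefficient matrix $(\Omega_{I\bar J})$ is positive-definite. It then has a volume form $\mu_\Omega$, given locally by $\det(\Omega_{I\bar J})^{\frac{n}{pN}}$, where $N=\binom np$. For a closed real $(1,1)$-form $\alpha$, write $\alpha_u=\alpha+dd^cu$, and consider the equation
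\begin{equation}\label{ma}
\mu_{\Omega_u}=e^{F+b}\omega^n,\qquad \Omega_u=\alpha_u\wedge\omega^{p-1}>0,
\end{equation}
for a function $u$ and a constant $b$. We say that $[\alpha]$ is {\sl $p$-admissible for $\omega$} if $\alpha_u\wedge\omega^{p-1}>0$ for some smooth $u$. George \cite[Theorem 1.1]{George} proved that in this case \eqref{ma} has a smooth solution for every smooth $F$. The case $p=n-1$ is due to Tosatti-Weinkove \cite{TW17}. What remains is to decide which classes are $p$-admissible. For $p=1$ this is the theorem of Demailly-P\u{a}un. For $p=n$ the condition makes sense as well, and reduces to $\int_M\alpha\wedge\omega^{n-1}>0$. In between we prove the following.

\begin{theorem}\label{thm-ma}
Let $1<p<n$. There exist a projective manifold $M$ of dimension $n$, two K\"ahler metrics $\omega_+$ and $\omega_-$ in the same integral class, and a rational class $[\alpha]$, such that \eqref{ma} has a solution for every $F$ when $\omega=\omega_+$, and has no solution for any $F$ when $\omega=\omega_-$.
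\end{theorem}

Numerical criteria in the spirit of \cite{DP04} were conjectured for other equations by Lejmi-Sz\'ekelyhidi \cite{LS15} and Sz\'ekelyhidi \cite{Sz18}. They have been established in many cases, for example in \cite{Chen21, DaP21, FZZ26}. One of the most studied is the deformed Hermitian-Yang-Mills (dHYM) equation \cite{JY17}
\begin{equation}\label{dhym}
\sum_{i=1}^n\arctan\lambda_i=\theta,
\end{equation}
where the $\lambda_i$ are the eigenvalues of $\alpha_u$ with respect to $\omega$, and the phase $\theta$ is constant. Motivated by mirror symmetry, Collins-Jacob-Yau \cite{CJY20} and Collins-Yau \cite{CY18} proposed that its solvability is governed by an algebraic stability condition. In the supercritical range $|\theta|>(n-2)\frac\pi2$ this was confirmed by Chen \cite{Chen21} and Chu-Lee-Takahashi \cite{CLT24}. In particular, solvability in that range depends only on $[\omega]$ and $[\alpha]$. Collins-Shi \cite{CS} showed that Bridgeland stability alone does not imply solvability, which leaves open whether some other condition works for all phases. Our next theorem rules this out.

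\begin{theorem}\label{thm-dhym}
There is an $\epsilon_0>0$ with the following property. Suppose that $n\geq4$ and $|\theta|<(n-2)\frac\pi2$, or that $n=3$ and $\frac\pi2-\epsilon_0<|\theta|<\frac\pi2$. Then there exist a projective manifold $M$ of dimension $n$, two cohomologous K\"ahler metrics $\omega_+$ and $\omega_-$, and a class $[\alpha]$ such that
\begin{enumerate}
\item[(a)] for $\omega=\omega_+$, equation \eqref{dhym} has a smooth solution with phase $\theta$;
\item[(b)] for $\omega=\omega_-$, equation \eqref{dhym} has no $C^2$ solution with any constant phase.
\end{enumerate}
For a dense set of these $\theta$, both $[\omega_\pm]$ and $[\alpha]$ can be taken to be first Chern classes of line bundles.
\end{theorem}

So the threshold $(n-2)\frac\pi2$ in \cite{Chen21,CLT24} is sharp in every dimension $n\geq3$. Our examples are not Calabi-Yau manifolds, and we do not treat the remaining subcritical phases on threefolds.

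In view of Theorem \ref{thm-ma}, one may hope for an algebraic criterion for $[\alpha]$ to be $p$-admissible for {\sl some} metric. This is a classical problem. A line bundle $L$ is {\sl $q$-positive} if it has a smooth metric whose curvature has at least $n-q$ positive eigenvalues at every point. Equivalently, $c_1(L)$ is $(q+1)$-admissible for some Hermitian metric $\omega$, see \cite{Yang19}. It is {\sl $q$-ample} if for every coherent sheaf $\mathcal F$,
$$H^j(M,L^m\otimes\mathcal F)=0\qquad\text{for }j>q\text{ and }m\gg0.$$
By the Andreotti-Grauert theorem \cite{AG62}, a $q$-positive line bundle is $q$-ample. Demailly-Peternell-Schneider \cite{DPS96} asked whether the converse holds on projective manifolds, see also Totaro \cite{Totaro13}. It holds for $q=0$, and for $q=n-1$ by Matsumura \cite{Mat13} on surfaces and Yang \cite{Yang19} in general. Ottem \cite{Ottem12} found counterexamples for $\frac n2-1<q<n-2$. These works leave open the cases $q=1$ and $q=n-2$ with $n\geq 3$, and in particular that of threefolds.

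For an automorphism $\sigma$ of the field $\bC$, let $(M^\sigma,L^\sigma)$ be the pair obtained by applying $\sigma$ to the equations of $(M,L)$.

\begin{theorem}\label{thm-ag}
Let $0<q<n-1$. There exist a projective manifold $M$ of dimension $n$, a line bundle $L$ on $M$, and an automorphism $\sigma$ of $\bC$ such that
\begin{enumerate}
\item[(a)] $L^\sigma$ is $q$-positive on $M^\sigma$;
\item[(b)] the curvature of every smooth metric on $L$ has at least $\min(2q,n-1)$ negative eigenvalues at some point.
\end{enumerate}
In particular, $L$ is $q$-ample but not $q$-positive.
\end{theorem}

Thus for $0\leq q<n$, the converse of the Andreotti-Grauert theorem holds exactly when $q=0$ or $q=n-1$. It also cannot be repaired by another algebraic condition, since $(M,L)$ and $(M^\sigma,L^\sigma)$ are isomorphic as schemes with a line bundle. The number in (b) is optimal for $n\leq2q+1$, because by \cite{Yang19} a $q$-ample line bundle has a metric with one positive eigenvalue everywhere. We do not know whether it is optimal for $n>2q+1$.

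The main difficulty is to find an obstruction that separates two cohomologous metrics, or two conjugate varieties. Integration over subvarieties cannot do this. For \eqref{dhym} a smooth strict supersolution is not available either, as the phase is fixed modulo $2\pi$ by an integral. We use instead the minimum of finitely many smooth functions, each of which is a strict supersolution only where it attains the minimum. Such a barrier still works in the maximum principle, and it survives small deformations of the complex structure. It can therefore be built by hand on the projectivization of a split vector bundle, and then moved to nearby manifolds. For Theorems \ref{thm-ma} and \ref{thm-dhym} we use one threefold that degenerates to two different split models. The equation is solvable on one of them and has a barrier on the other.

Functions with corners of this type go back at least to Diederich-Forn{\ae}ss \cite{DF85}. On the split models we use Calabi's ansatz \cite{Calabi82}, which was applied to \eqref{dhym} by Jacob-Sheu \cite{JS22}. The closest precedent for Theorem \ref{thm-ag} is the recent disproof of Griffiths' conjecture by Du-Xie \cite{DX26}, and its Finsler version by Liu-Wan \cite{LW26}. The idea of placing a positive bundle and an analytically obstructed one in the same irreducible family appears in \cite{DX26}. The case $n=3$ of Theorem \ref{thm-ag} is related to the Finsler problem through the duality in \cite{Dem99}. Our proof does not use these results.

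Finally we consider the flow
\begin{equation}\label{flow}
\frac{\partial\Omega}{\partial t}=\frac{pN}{n}\sqrt{-1}\pbp\log\mu_\Omega\wedge\omega^{p-1},\qquad \Omega(0)=\alpha_0\wedge\omega^{p-1}>0,
\end{equation}
introduced in \cite{George}, and studied for $p=n-1$ in \cite{TW17,Gill14}. For $p=1$ it is the K\"ahler-Ricci flow, whose maximal time is cohomological by Tian-Zhang \cite{TZ06}. This is special to $p=1$.

\begin{theorem}\label{thm-flow}
Let $1<p<n$. There exist a projective manifold $M$ of dimension $n$, a closed real $(1,1)$-form $\alpha_0$, and two cohomologous K\"ahler metrics $\omega_\pm$ with $\alpha_0\wedge\omega_\pm^{p-1}>0$, such that the maximal existence time of \eqref{flow} is strictly larger for $\omega_+$ than for $\omega_-$.
\end{theorem}

\section{Preliminaries}

\subsection{\bf Notations and conventions:}
We put $d^c=\frac{\sqrt{-1}}{4\pi}(\bar\partial-\partial)$, so that $dd^c=\frac{\sqrt{-1}}{2\pi}\pbp$. Curvature forms are normalized to represent Chern classes. Thus replacing a metric $h$ on a line bundle by $he^{-u}$ adds $dd^cu$ to its curvature. For a vector bundle $V$, the bundle of lines in $V$ is $\bP(V)$. Pullbacks under projections are not written.

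Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of a real $(1,1)$-form $\alpha$ with respect to a Hermitian metric $\omega$, and set
$$S_p(\alpha,\omega)=\lambda_1+\dots+\lambda_p,\qquad P(\alpha,\omega)=\sum_i\arctan\lambda_i .$$
In an orthonormal frame that diagonalizes $\alpha$, the matrix of $\alpha\wedge\omega^{p-1}$ is a positive multiple of the diagonal matrix with entries $\sum_{i\in I}\lambda_i$, $|I|=p$. Hence
$$\alpha\wedge\omega^{p-1}>0\quad\Longleftrightarrow\quad S_p(\alpha,\omega)>0.$$
Below, $\Psi(\alpha,\omega)$ stands for one of $S_p$, $P$ or $\lambda_k$. Each of these is continuous, and is nondecreasing in $\alpha$ by the min-max principle.

\subsection{\bf Barriers:}

\begin{definition}
A {\sl barrier} for $(\alpha,\omega)$ at level $c$ is a finite collection of smooth functions $v_1,\dots,v_m$ on $M$ such that, for each $j$,
$$\Psi(\alpha_{v_j},\omega)<c\qquad\text{on the set }\{v_j=\min_iv_i\}.$$
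\end{definition}

The existence of a barrier is not affected by adding $dd^cw$ to $\alpha$, since $w$ can be subtracted from every $v_j$. So we may speak of a barrier for a class.

\begin{lemma}\label{comparison}
Suppose that $M$ is compact and that $(\alpha,\omega)$ has a barrier at level $c$. Then for every $u\in C^2(M)$ there is a point at which $\Psi(\alpha_u,\omega)<c$.
\end{lemma}

\begin{proof}
Let $v=\min_iv_i$, let $z_0$ be a maximum point of $u-v$, and choose $j$ with $v_j(z_0)=v(z_0)$. Since $v_j\geq v$, the function $u-v_j$ also has a maximum at $z_0$. So $\alpha_u\leq\alpha_{v_j}$ at $z_0$, and the claim follows from the monotonicity of $\Psi$.
\end{proof}

\subsection{\bf Stability under deformations:}
Let $\cM\to T$ be a proper holomorphic submersion of complex manifolds, with fibers $M_t$, and let $0\in T$. Let $\alpha$ and $\omega$ be smooth real $(1,1)$-forms on $\cM$, with restrictions $\alpha(t)$ and $\omega(t)$ to $M_t$. Assume that $\omega(0)>0$.

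\begin{lemma}\label{stability}
Each of the following properties holds for all $t$ near $0$ if it holds for $t=0$.
\begin{enumerate}
\item[(i)] The pair $(\alpha(t),\omega(t))$ has a barrier at level $c$.
\item[(ii)] There is a smooth $u$ with $\Psi(\alpha(t)_u,\omega(t))>c$ everywhere on $M_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Shrink $T$ so that every $\omega(t)$ is positive. For (i), extend the functions $v_j$ smoothly to $\cM$. Evaluating $\Psi$ on the restrictions of $\alpha+dd^cv_j$ and $\omega$ to the fibers gives a continuous function $\Psi_j$ on $\cM$. The set
$$\bigcup_j\{v_j=\min_iv_i,\ \Psi_j\geq c\}$$
is closed and does not meet $M_0$. By properness it does not meet the nearby fibers. The proof of (ii) is the same, after extending $u$.
\end{proof}

\section{A threefold with two degenerations}

Let $B=\bP^1\times\bP^1$. Let $\eta_1,\eta_2$ be the Fubini-Study forms of area one on its factors, and put
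$$\chi=6\eta_1+8\eta_2 .$$
On a $\bP^1$-bundle over $B$, we denote by $\zeta$ the first Chern class of the relative tangent bundle. We work with the classes
$$[\omega]=\zeta+\tfrac32[\chi],\qquad A_{\kappa,\beta}=-\kappa\zeta+\beta[\chi],\qquad\kappa,\beta\in\bR.$$
Note that $[\omega]=\zeta+9[\eta_1]+12[\eta_2]$ is integral.

\subsection{\bf The split models:}
For positive integers $a_1,a_2$, let $Y_{a_1,a_2}=\bP(\cO\oplus\cO(-a_1,a_2))$. Give $\cO(-a_1,a_2)$ a metric of curvature $-a_1\eta_1+a_2\eta_2$, and let $\rho=\log|w|^2$ on the complement of its zero section. Then $x=\tanh(\rho/2)$ extends to a smooth function $Y_{a_1,a_2}\to[-1,1]$, and
$$dd^c\rho=a_1\eta_1-a_2\eta_2,\qquad\frac{dx}{d\rho}=\frac{1-x^2}{2}.$$
The form $\eta_0=dx\wedge d^c\rho$ extends to a smooth semipositive form of rank one that is positive on the fibers. So $\eta_0,\eta_1,\eta_2$ are simultaneously diagonal in a suitable frame at each point.

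For $y\in C^\infty([-1,1])$, define the smooth closed $(1,1)$-form
$$\gamma_y=d\big(y(x)\,d^c\rho\big)=y'(x)\eta_0+y(x)(a_1\eta_1-a_2\eta_2).$$
If $y(\pm1)=0$, then
\begin{equation}\label{potential}
\gamma_y=dd^c\big(v(x)\big),\qquad\text{where}\quad v'(x)=\frac{2y(x)}{1-x^2},
\end{equation}
and $v$ is smooth on $[-1,1]$. The form $\eta_0$ is a metric on the relative tangent bundle, with curvature $-dd^c\log(1-x^2)=\gamma_x$. Hence $[\gamma_x]=\zeta$, and $\gamma_y+\beta\chi$ represents $A_{\kappa,\beta}$ whenever
\begin{equation}\label{boundary}
y(-1)=\kappa,\qquad y(1)=-\kappa .
\end{equation}

We need the two models $Y^+=Y_{6,8}$ and $Y^-=Y_{8,6}$. On both of them,
$$\omega_0=\gamma_x+\tfrac32\chi=\eta_0+(9+a_1x)\eta_1+(12-a_2x)\eta_2$$
is a K\"ahler metric in the class $[\omega]$. The eigenvalues of $\gamma_y+\beta\chi$ with respect to $\omega_0$, in no particular order, are $\nu_0=y'$ and
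\begin{align}
\nu_1&=\frac{\beta+y}{\frac32+x},&\nu_2&=\frac{\beta-y}{\frac32-x}&&\text{on }Y^+,\label{plus}\\
\nu_1&=\frac{\frac34\beta+y}{\frac98+x},&\nu_2&=\frac{\frac43\beta-y}{2-x}&&\text{on }Y^-.\label{minus}
\end{align}

A barrier corresponds to a function $y$ with a downward jump.

\begin{lemma}\label{jump}
Let $x_*\in(-1,1)$. Let $y_1$ and $y_2$ be smooth functions on neighborhoods of $I_1=[-1,x_*]$ and $I_2=[x_*,1]$, with
$$y_1(-1)=\kappa,\qquad y_2(1)=-\kappa,\qquad y_1(x_*)>y_2(x_*).$$
Suppose that $\Psi(\gamma_{y_j}+\beta\chi,\omega_0)<c$ for $x\in I_j$, $j=1,2$. Then $(A_{\kappa,\beta},\omega_0)$ has a barrier at level $c$.
\end{lemma}

\begin{proof}
Choose $g\in C^\infty([-1,1])$ that is positive on $(-1,1)$, vanishes at $\pm1$, and equals $y_1-y_2$ near $x_*$. Redefine $y_1$ to be $y_2+g$ on $I_2$, and $y_2$ to be $y_1-g$ on $I_1$. Both functions are now smooth on $[-1,1]$ and satisfy \eqref{boundary}. Let $\alpha=-\kappa\gamma_x+\beta\chi$. By \eqref{potential} there are smooth functions $v_j(x)$ with $\alpha_{v_j}=\gamma_{y_j}+\beta\chi$ and $v_j(x_*)=0$. On $(-1,1)$ we have $(v_1-v_2)'=2g/(1-x^2)>0$. So $v_j$ is the smaller of the two exactly for $x\in I_j$.
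\end{proof}

\subsection{\bf The threefold $X$:}
Let $\Delta\subset B$ be the diagonal. The line bundles $\cO(7,0)$ and $\cO(0,7)$ both restrict to $\cO_\Delta(7)$. Taking the difference of the two restriction maps, define
$$V=\ker\big(\cO(7,0)\oplus\cO(0,7)\longrightarrow\cO_\Delta(7)\big),\qquad X=\bP(V).$$
The sheaf $V$ is locally free of rank two, being an elementary modification along a smooth curve. It is a bundle of the type studied by Schwarzenberger \cite{Sch61}. It maps onto each of the two summands, and the kernel is the other summand twisted by $-\Delta$. This gives two exact sequences
\begin{align*}
&0\to\cO(6,-1)\to V\to\cO(0,7)\to0,\\
&0\to\cO(-1,6)\to V\to\cO(7,0)\to0 .
\end{align*}
Multiply the extension class of either sequence by $t\in\bC$, and projectivize. We obtain two smooth families $\cX^\pm\to\bC$ of $\bP^1$-bundles over $B$. Their fibers over $t\neq0$ are isomorphic to $X$ over $B$, and their central fibers are
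$$\bP(\cO(6,-1)\oplus\cO(0,7))=Y^+,\qquad\bP(\cO(-1,6)\oplus\cO(7,0))=Y^- .$$

The classes $\zeta$, $[\eta_1]$, $[\eta_2]$ are Chern classes of line bundles on the total spaces $\cX^\pm$. Consider a closed real $(1,1)$-form on $Y^\pm$ whose class is a linear combination of them. By the $\pbp$-lemma, it differs from the same combination of curvature forms by $dd^c$ of a function, and this function can be extended to $\cX^\pm$. So the form extends to a closed $(1,1)$-form on $\cX^\pm$ that represents the same combination on every fiber.

Applying this to $\omega_0$, we get two families of K\"ahler metrics
$$\omega_+(t),\ \omega_-(t)\ \in\ \zeta+\tfrac32[\chi]\qquad\text{on }X,$$
defined for small $t\neq0$. By Lemma \ref{stability}, a barrier for $A_{\kappa,\beta}$ on $(Y^-,\omega_0)$ gives one on $(X,\omega_-(t))$ for small $t$. In the same way, $2$-admissibility passes from $(Y^+,\omega_0)$ to $(X,\omega_+(t))$.

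\section{The Monge-Amp\`ere equation for $(p,p)$-forms}\label{section-ma}

In this section $\kappa=1$ and $\Psi=S_2$. Note that $S_2$ is the smallest of the three sums $\nu_i+\nu_j$, $i\neq j$.

\begin{lemma}\label{ma-plus}
For $\beta>\frac52$ close to $\frac52$, the class $A_{1,\beta}$ is $2$-admissible on $(Y^+,\omega_0)$.
\end{lemma}

\begin{proof}
Let $\epsilon=\frac13(2\beta-5)>0$, and define
$$y(x)=\beta-\frac{\frac52(\beta-1)}{\frac32-x}+\epsilon(1+x),\qquad -1\leq x\leq0 .$$
Then $y(-1)=1$ and $y(0)=0$, and $y$ is decreasing if $\beta$ is close to $\frac52$. So $0\leq y\leq1$, and \eqref{plus} gives
$$\nu_1\geq\tfrac23\beta\geq\nu_2>0,\qquad(\tfrac32-x)(\nu_0+\nu_2)=\epsilon(\tfrac12-2x)>0$$
on $[-1,0]$. Hence $S_2>0$ there.

Extend $y$ to $[-1,1]$ as an odd function. It is $C^1$ and satisfies \eqref{boundary}. The reflection $x\mapsto-x$ preserves $\nu_0$ and exchanges $\nu_1$ with $\nu_2$, so $S_2>0$ on all of $[-1,1]$. This inequality persists when $y$ is approximated in $C^1$ by a smooth function with the same boundary values.
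\end{proof}

\begin{lemma}\label{ma-minus}
For $\beta$ close to $\frac52$, the class $A_{1,\beta}$ has a barrier at level $0$ on $(Y^-,\omega_0)$.
\end{lemma}

\begin{proof}
All the inequalities are strict, so it is enough to take $\beta=\frac52$. Then \eqref{minus} reads
$$\nu_1=\frac{\frac{15}8+y}{\frac98+x},\qquad\nu_2=\frac{\frac{10}3-y}{2-x}.$$
Let $x_*=0$ and $\epsilon=\frac1{50}$, and put
$$y_1=\frac{10}3-\frac7{2-x}-\epsilon(1+x),\qquad y_2=-\frac{15}8+\frac{119}{8(9+8x)}+\epsilon(1-x).$$
Then $y_1(-1)=1$ and $y_2(1)=-1$, while
$$y_1(0)=-\tfrac16-\epsilon>-\tfrac29+\epsilon=y_2(0).$$
We compute
\begin{align*}
(2-x)(\nu_0+\nu_2)&=\epsilon(2x-1)<0&&\text{for }y=y_1,\ -1\leq x\leq0,\\
(\tfrac98+x)(\nu_0+\nu_1)&=-\epsilon(\tfrac18+2x)<0&&\text{for }y=y_2,\ 0\leq x\leq1 .
\end{align*}
So $S_2<0$ on both intervals, and Lemma \ref{jump} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ma}]
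Fix a rational $\beta>\frac52$ for which both lemmas hold, and fix a small $t\neq0$. On $X$, the class $A_{1,\beta}$ then contains a form $\alpha'$ with $S_2(\alpha',\omega_+(t))>0$, and it has a barrier at level $0$ for $\omega_-(t)$.

Let $E$ be an elliptic curve, and let $e_1,\dots,e_{n-3}$ be the flat forms of area one on the factors of $E^{n-3}$. For a large integer $\Lambda$, set
\begin{equation}\label{product}
M=X\times E^{n-3},\qquad\omega_\pm=\omega_\pm(t)+\sum_{i=1}^{n-3}e_i,\qquad\alpha=\alpha'+\Lambda\sum_{i=p-1}^{n-3}e_i .
\end{equation}
The eigenvalues of $\alpha$ are the three eigenvalues of $\alpha'$, the value $0$ repeated $p-2$ times, and $\Lambda$ repeated $n-p-1$ times.

Take $\omega=\omega_+$, and consider a sum of $p$ of these eigenvalues. If it includes $\Lambda$, it is positive for $\Lambda$ large. Otherwise it is the sum of two or three eigenvalues of $\alpha'$, and is again positive. So $[\alpha]$ is $p$-admissible for $\omega_+$, and \eqref{ma} is solvable for every $F$ by \cite[Theorem 1.1]{George}.

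For $\omega=\omega_-$ and any function $v$ on $X$, we have $S_p(\alpha_v,\omega_-)\leq S_2(\alpha'_v,\omega_-(t))$. So the barrier on $X$ pulls back to a barrier for $S_p$ at level $0$ on $M$. By Lemma \ref{comparison}, $[\alpha]$ is not $p$-admissible for $\omega_-$.
\end{proof}

\section{The deformed Hermitian-Yang-Mills equation}

In this section $\Psi=P$. For large real $\kappa$ we take
$$\beta=\frac3{2\kappa},\qquad\theta_\kappa=-\frac\pi2+3\arctan\frac1\kappa=-\frac\pi2+\frac3\kappa+O(\kappa^{-3}).$$
If $u$ solves \eqref{dhym}, then $(\omega+\sqrt{-1}\alpha_u)^n$ is a positive function times $e^{\sqrt{-1}\theta}\omega^n$. Hence
\begin{equation}\label{argument}
\theta\equiv\arg\int_M(\omega+\sqrt{-1}\alpha)^n\pmod{2\pi},
\end{equation}
and the right side depends only on the classes.

\begin{lemma}\label{dhym-plus}
For small $t\neq0$, equation \eqref{dhym} on $(X,\omega_+(t))$ has a smooth solution with phase $\theta_\kappa$ in the class $A_{\kappa,\beta}$.
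\end{lemma}

\begin{proof}
On $Y^+$ take $y=-\kappa x$, and write $z=1+\sqrt{-1}/\kappa$. By \eqref{plus},
\begin{align*}
1+\sqrt{-1}\nu_0&=-\sqrt{-1}\kappa z,\\
(\tfrac32+x)(1+\sqrt{-1}\nu_1)&=z(\tfrac32-\sqrt{-1}\kappa x),\\
(\tfrac32-x)(1+\sqrt{-1}\nu_2)&=z(\tfrac32+\sqrt{-1}\kappa x).
\end{align*}
The product of the right sides has constant argument. So $P$ is constant, and at $x=0$ we find $P=\theta_\kappa$. This solves \eqref{dhym} on $Y^+$.

Extend this form to $\cX^+$, with restrictions $\alpha(t)$ to the fibers, and identify the nearby fibers with $Y^+$ by a smooth trivialization. Consider the map
$$(t,u,c)\longmapsto P(\alpha(t)_u,\omega_+(t))-c\ \in C^{1/2}(Y^+),$$
where $c\in\bR$, and $u\in C^{2,1/2}(Y^+)$ has mean zero. Its derivative in $(u,c)$ at $(0,0,\theta_\kappa)$ is $(u,c)\mapsto\mathcal Lu-c$. Here $\mathcal L$ is a second-order elliptic operator with no term of order zero, since $\arctan$ has positive derivative. This linear map has index zero, and it is injective by the maximum principle. So it is invertible.

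The implicit function theorem now gives a solution for small $t$, with phase $c(t)$ close to $\theta_\kappa$. It is smooth by the Schauder estimates. The integral in \eqref{argument} is the same on all the fibers, so $c(t)=\theta_\kappa$.
\end{proof}

\begin{lemma}\label{dhym-minus}
For all large $\kappa$, the class $A_{\kappa,\beta}$ has a barrier at level $\theta_\kappa$ on $(Y^-,\omega_0)$.
\end{lemma}

\begin{proof}
We first construct $y_2$. Define a smooth increasing function $r(x)>0$ by
$$x=r+\tfrac14(1-r^{-2}).$$
Then $r(1)=1$, and
\begin{equation}\label{ode}
\frac1{r'}=1+\frac1{2r^3}=3-\frac{2x-\frac12}{r}.
\end{equation}
Let $y_2=-\kappa r$. On $[-1,1]$ the functions $r$ and $r'$ are bounded away from zero. So \eqref{minus} gives, uniformly on this interval,
\begin{align*}
\arctan\nu_0&=-\frac\pi2+\frac1{\kappa r'}+O(\kappa^{-3}),\\
\arctan\nu_1&=-\frac\pi2+\frac{\frac98+x}{\kappa r}+O(\kappa^{-3}),\\
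\arctan\nu_2&=\frac\pi2-\frac{2-x}{\kappa r}+O(\kappa^{-3}).
\end{align*}
Adding these and using \eqref{ode}, we get
$$P=-\frac\pi2+\frac1\kappa\Big(3-\frac3{8r}\Big)+O(\kappa^{-3}).$$
Since $r\leq1$, this is less than $\theta_\kappa$ on $[-1,1]$ for large $\kappa$.

Next, at the point $x=-1$, $y=\kappa$, we have
$$\arctan\nu_1+\arctan\nu_2=\Big(\frac\pi2-\frac1{8\kappa}\Big)+\Big(-\frac\pi2+\frac3\kappa\Big)+O(\kappa^{-3})<\theta_\kappa+\frac\pi2$$
for large $\kappa$. Fix such a $\kappa$, and let $y_1=\kappa-K(1+x)$. As $K\to\infty$, we have $\arctan\nu_0\to-\frac\pi2$, so we can fix $K$ with $P<\theta_\kappa$ at $x=-1$. By continuity, there is an $x_*>-1$ such that $P<\theta_\kappa$ and $y_1>0$ on $[-1,x_*]$. Then $y_1(x_*)>0>y_2(x_*)$, and Lemma \ref{jump} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dhym}]
Replacing $\alpha$ by $-\alpha$ changes the sign of the phase, so we may assume $\theta\leq0$. We claim that
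$$\theta=\theta_\kappa+(n-3)\arctan s$$
for some $s\in\bR$ and some $\kappa$ large enough for Lemma \ref{dhym-minus}, with $\theta_\kappa<0$. Indeed, $\theta_\kappa$ decreases continuously to $-\frac\pi2$ as $\kappa\to\infty$. For $n=3$ this gives the claim, with a suitable $\epsilon_0$. For $n\geq4$, it gives $|\theta-\theta_\kappa|<(n-3)\frac\pi2$ for large $\kappa$, and we can solve for $s$.

Fix a small $t\neq0$, and let $M$ and $\omega_\pm$ be as in \eqref{product}. Let $\alpha=\alpha'+s\sum_ie_i$, where now $\alpha'\in A_{\kappa,\beta}$ is the solution given by Lemma \ref{dhym-plus}. Then $P(\alpha,\omega_+)=\theta$, which proves (a).

Suppose that $P(\alpha_u,\omega_-)=\theta'$ is constant for some $u\in C^2(M)$. By (a) and \eqref{argument}, we have $\theta'\equiv\theta\pmod{2\pi}$. The barrier on $(X,\omega_-(t))$ given by Lemmas \ref{dhym-minus} and \ref{stability} pulls back to a barrier at level $\theta$ on $M$. So $\theta'<\theta$ by Lemma \ref{comparison}. On the other hand, at a minimum point of $u$,
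$$\theta'\geq P(\alpha,\omega_-)>-\frac{3\pi}2+(n-3)\arctan s>\theta-2\pi .$$
This is a contradiction, and (b) follows.

If $\kappa$ and $s$ are rational, then so is $[\alpha]$, and such choices give a dense set of phases. Multiplying $\alpha$ and $\omega_\pm$ by the same positive integer does not change \eqref{dhym}, and makes both classes integral.
\end{proof}

\section{The converse of the Andreotti-Grauert theorem}

We recall the curvature of the tautological line bundle. Let $W$ be a Hermitian holomorphic vector bundle with curvature $\Theta_W$. The induced metric on $\cO(-1)\to\bP(W)$ has curvature
\begin{equation}\label{tautological}
-\omega_{FS}+\frac{\langle\Theta_Ww,w\rangle}{|w|^2}
\end{equation}
at the point $[w]$. Here $\omega_{FS}$ is positive on the fibers and vanishes on the horizontal spaces of the Chern connection, and the second term is a $(1,1)$-form on the base.

\subsection{\bf A family of vector bundles:}
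Fix $r\geq2$ and put $d=2r-1$. On $(\bP^1)^r$, let $\eta_1,\dots,\eta_r$ be the Fubini-Study forms of area one, let $\eta=\sum_i\eta_i$, and let $H_i$ be the pullback of $\cO(1)$ from the $i$-th factor.

Consider tuples $f=(f_1,\dots,f_r)$, where each $f_i$ is a vector of $2r$ binary forms of degree $d$. Let $T$ be the set of those $f$ for which $f_1(x_1),\dots,f_r(x_r)$ are linearly independent at every point $x\in(\bP^1)^r$. It is Zariski open in an affine space. For $f\in T$, define a vector bundle $W_f$ of rank $r$ by
$$0\longrightarrow\bigoplus_{i=1}^rH_i^{-d}\xrightarrow{\ f\ }\cO^{\oplus2r}\longrightarrow W_f\longrightarrow0 .$$
The manifolds $X_f=\bP(W_f)$ have dimension $2r-1$. They form a smooth projective family over $T$, defined over $\bQ$.

We single out two points of $T$. In the tuple $f^0$, the entries of $f_i^0$ in positions $2i-1$ and $2i$ are the $d$-th powers of the two homogeneous coordinates, and all other entries are zero. Then $f^0\in T$, and
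$$W_{f^0}=H_1^d\oplus\dots\oplus H_r^d .$$
The tuple $f^1\in T$ is chosen so that, for each $i$, the $2r$ entries of $f_i^1$ are a basis of the binary forms of degree $d$. It exists because this is a nonempty Zariski open condition.

For a positive integer $m$, define a line bundle on the family by
$$L_f=\cO(-m)\otimes H_1^{-1}\otimes\dots\otimes H_r^{-1}.$$

\begin{lemma}\label{ag-plus}
For $m$ large, $L_{f^1}$ has a metric whose curvature has $r$ positive eigenvalues at every point.
\end{lemma}

\begin{proof}
Let $K_i$ be the kernel of the map $\cO^{\oplus2r}\to H_i^d$ dual to $f_i^1$. On $\bP^1$, the kernel of the evaluation map $H^0(\cO(d))\otimes\cO\to\cO(d)$ is $\cO(-1)^{\oplus d}$. So $K_i$ has a Hermitian metric $|\cdot|_i$ with curvature $-\eta_i\,\mathrm{Id}$.

The dual bundle $W_{f^1}^*$ is the intersection of the $K_i$. Embed it diagonally in $\bigoplus_iK_i$, and give it the induced metric $|\xi|^2=\sum_i|\xi|_i^2$. Curvature decreases in holomorphic subbundles, so
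$$\langle\Theta_{W_{f^1}^*}\xi,\xi\rangle\leq-\sum_i|\xi|_i^2\,\eta_i\leq-c|\xi|^2\eta$$
for some $c>0$. The last step holds because each $|\cdot|_i$ is a norm on $W^*_{f^1}$ and the base is compact. For the dual metric we get $\langle\Theta_{W_{f^1}}w,w\rangle\geq c|w|^2\eta$. By \eqref{tautological}, the curvature of $L_{f^1}$ is positive on the horizontal spaces when $mc>1$.
\end{proof}

We fix such an $m$, and a Hermitian metric on the total space of the family.

\begin{lemma}\label{ag-minus}
The class $c_1(L_{f^0})$ has a barrier at level $0$ for $\Psi=\lambda_{2r-2}$.
\end{lemma}

\begin{proof}
Give $H_i^d$ a metric of curvature $d\cdot\eta_i$, and write $w=(w_1,\dots,w_r)\in W_{f^0}$. Fix $0<\delta<\frac1{md}$, and consider the Hermitian metrics
$$N_0(w)=\sum_i|w_i|^2,\qquad N_j(w)=|w_j|^2+\delta\sum_{i\neq j}|w_i|^2,\quad1\leq j\leq r .$$
Let $\alpha$ be the curvature of the metric on $L_{f^0}$ induced by $N_0$, and let $v_j=-m\log(N_j/N_0)$ for $1\leq j\leq r$. These are smooth functions on $X_{f^0}$, and $\alpha_{v_j}$ is the curvature induced by $N_j$. By \eqref{tautological},
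$$\alpha_{v_j}=-m\,\omega_{FS}+\Big(md\frac{|w_j|^2}{N_j}-1\Big)\eta_j+\sum_{i\neq j}\Big(md\frac{\delta|w_i|^2}{N_j}-1\Big)\eta_i ,$$
where $\omega_{FS}$ is taken with respect to $N_j$.

For $1\leq i,j\leq r$ we have $N_j-N_i=(1-\delta)(|w_j|^2-|w_i|^2)$. So where $v_j$ is the smallest of $v_1,\dots,v_r$, we have $|w_i|^2\leq|w_j|^2\leq N_j$ for all $i$. There the coefficient of each $\eta_i$ with $i\neq j$ is at most $md\delta-1<0$. Together with the $r-1$ directions along the fiber, this gives a subspace of dimension $2r-2$ on which $\alpha_{v_j}$ is negative-definite.
\end{proof}

\subsection{\bf Proof of Theorem \ref{thm-ag}:}
Given $0<q<n-1$, set
$$r=\min(q+1,n-q),\qquad k=n-q-r,\qquad l=q+1-r .$$
Then $r\geq2$, $k,l\geq0$, and $(2r-1)+k+l=n$. For $f\in T$, let
$$M_f=X_f\times\bP^k\times\bP^l,\qquad\mathcal L_f=L_f\boxtimes\cO(1)\boxtimes\cO(-1),$$
with the standard metrics on the last two factors.

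By Lemma \ref{ag-plus}, $\mathcal L_{f^1}$ has a metric with $r+k=n-q$ positive eigenvalues everywhere. By Lemma \ref{stability}(ii), $\mathcal L_f$ is $q$-positive for all $f$ in a Euclidean neighborhood $U_1$ of $f^1$.

The barrier of Lemma \ref{ag-minus} pulls back to $M_{f^0}$, where it gains $l$ negative eigenvalues. Their number becomes
$$2r-2+l=q+r-1=\min(2q,n-1).$$
By Lemmas \ref{stability}(i) and \ref{comparison}, statement (b) of the theorem holds for $\mathcal L_f$ for all $f$ in a Euclidean neighborhood $U_0$ of $f^0$.

The tuples whose coefficients are algebraically independent over $\bQ$ are dense in $T$. Choose two of them, $f\in U_0$ and $f'\in U_1$. Extending both sets of coefficients to transcendence bases of $\bC$, we find an automorphism $\sigma$ of $\bC$ with $\sigma(f)=f'$. Since the family is defined over $\bQ$,
$$(M_f^\sigma,\mathcal L_f^\sigma)=(M_{f'},\mathcal L_{f'}).$$
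So (a) and (b) hold for $(M,L)=(M_f,\mathcal L_f)$.

By the Andreotti-Grauert theorem, $L^\sigma$ is $q$-ample. The isomorphism of schemes $M^\sigma\cong M$ identifies coherent sheaves and their cohomology groups, so $L$ is $q$-ample too. It is not $q$-positive, because $\min(2q,n-1)\geq q+1$. \qed

\section{The geometric flow}

We prove Theorem \ref{thm-flow}. Let $c=2\pi pN/n$, and let $\mathrm{Ric}(\omega)$ be the Ricci form, normalized to represent $c_1(M)$. Integrating \eqref{flow} in time shows that every smooth positive solution has the form
$$\Omega(t)=\big(\alpha_0-ct\,\mathrm{Ric}(\omega)+dd^cu_t\big)\wedge\omega^{p-1},\qquad u_t=c\int_0^t\log\frac{\mu_{\Omega(s)}}{\omega^n}\,ds .$$
So the class $[\alpha_0]-ct\,c_1(M)$ is $p$-admissible for $\omega$ as long as the flow exists. Conversely, by \cite[Theorem 1.3]{George}, the flow exists on $[0,T(\omega))$, where
$$T(\omega)=\sup\{t>0:\ [\alpha_0]-ct\,c_1(M)\text{ is $p$-admissible for }\omega\}.$$

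Take $M$, $\omega_\pm$, $\alpha$, $\beta$ and $\Lambda$ from the proof of Theorem \ref{thm-ma}, and put
$$\alpha_0=\beta\chi+2\eta_1+2\eta_2+\Lambda\sum_{i=p-1}^{n-3}e_i .$$
This form is semipositive, and its kernel has dimension $p-1$. Hence $\alpha_0\wedge\omega^{p-1}>0$ for every metric $\omega$. Since $c_1(M)=\zeta+2[\eta_1]+2[\eta_2]$, we have
$$[\alpha_0]-c_1(M)=[\alpha].$$
This class is not $p$-admissible for $\omega_-$, so the flow with background metric $\omega_-$ cannot exist past the time $1/c$. It is $p$-admissible for $\omega_+$, and admissibility is an open condition on the class. So $T(\omega_+)>1/c$. This completes the proof. \qed

\end{document}
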